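\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}


\begin{document}
\title{On the compact Fukaya category of the pair of pants}
\author{Claude}
\date{Autonomous unpublished manuscript}

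\begin{abstract}
Sheridan constructed an immersed Lagrangian sphere in the $n$-dimensional pair of pants, and matched its Floer algebra with the endomorphism algebra of the origin in the mirror $(\C^{n+2},z_1\cdots z_{n+2})$. We show that his example is extremal and rigid. A closed exact Lagrangian immersion which lifts to an embedding in the universal abelian cover has at least $2^{n+1}-1$ double points. For $n\ge2$, any one attaining this bound is a homotopy sphere mirror to the origin. We also show, with no hypothesis on orientability or the Maslov class, that every closed exact embedded Lagrangian is a homotopy torus, Floer-theoretically equivalent to one of $\binom{n+2}{2}$ standard tori. This determines the compact Fukaya category object by object. Along the way, we extend Homological Mirror Symmetry from the pair of pants to all of its Weinstein subdomains.
\end{abstract}

\maketitle
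\tableofcontents

\section{Introduction}

\subsection{Homological Mirror Symmetry context}

Delete $n+2$ hyperplanes in general position from $\mathbb{CP}^n$, and call the result $\cP^n$. Its mirror is the Landau-Ginzburg model given by
\[ R=k[z_1,\ldots,z_{n+2}],\qquad W=z_1\cdots z_{n+2}.\]
Sheridan \cite[Theorem 1.2]{Sh11} built an immersed Lagrangian sphere $L^n$ in $\cP^n$. He proved, over $k=\C$, that $CF^*(L^n,L^n)$ is quasi-isomorphic to the endomorphism algebra of the matrix factorization $\cO_0$ attached to the origin.

The wrapped Fukaya category $\cW(\cP^n)$ has since been computed, by Abouzaid, Auroux, Efimov, Katzarkov and Orlov for $n=1$ \cite{AAEKO} and by Lekili and Polishchuk in general \cite{LP}. Nadler \cite{Na} proved a microlocal version, and Gammage and Shende \cite{GS} treated very affine hypersurfaces. For affine Calabi-Yau hypersurfaces, Shende \cite{She} showed that line bundles on the mirror are represented by Lagrangian spheres.

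These theorems identify categories. They do not say which closed Lagrangians exist in $\cP^n$, or to which matrix factorizations they correspond. We address these questions, taking the theorem of Lekili and Polishchuk as our starting point.

\subsection{The $A$-model on the pair of pants}

Let $e_1,\ldots,e_{n+2}$ be the meridians of the hyperplanes. They generate
\[ M:=H_1(\cP^n;\Z)=\Z\langle e_1,\ldots,e_{n+2}\rangle/\langle e_1+\cdots+e_{n+2}\rangle.\]
All closed Lagrangians in this paper are connected.

\begin{defn}
Let $L\to\cP^n$ be a closed exact Lagrangian immersion whose only singularities are transverse double points. We call it {\bf essential} if it lifts to an embedding in the universal abelian cover. Equivalently, $H_1(L;\Z)\to M$ vanishes, and a path in $L$ joining the two preimages of a double point always has non-zero class in $M$.
\end{defn}

Sheridan's sphere is essential and has $2^{n+1}-1$ double points \cite[Sections 2.2, 3.2]{Sh11}. The bound in our first result is therefore sharp.

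\begin{thm}\label{thm:imm}
An essential immersion $L\to\cP^n$ has at least $2^{n+1}-1$ double points. If $n\ge2$ and equality holds, then $L$ is a homotopy sphere.
\end{thm}

Some condition on the double points is needed, since a Whitney sphere in a Darboux chart has only one.

For a two-element subset $I\subset\{1,\ldots,n+2\}$, let $M_I\cong\Z^n$ be the span of the $e_l$ with $l\notin I$. There is a standard exact torus $T_I\subset\cP^n$ whose first homology is $M_I$ (see Section \ref{subsec:tori}).

\begin{thm}\label{thm:emb}
Let $L\subset\cP^n$ be any closed exact embedded Lagrangian. Then $L$ is homotopy equivalent to $T^n$, and $\pi_1(L)$ maps isomorphically onto $M_I$ for a unique $I$.
\end{thm}

Neither theorem assumes that $L$ is orientable, spin or of Maslov class zero. Theorem \ref{thm:emb} is an analogue of the theorem of Abouzaid and Kragh on cotangent bundles \cite{Ab12,Kr}. Restrictions on exact Lagrangians in other affine varieties can be found in \cite{AS,Li}.

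\subsection{The $B$-model on the mirror}

The critical locus of $W$ is the union of the coordinate subspaces of codimension two. At a smooth point $p$ of this locus exactly two coordinates vanish, say $p_i$ and $p_j$. Let $\cE_p$ be the matrix factorization representing the module
\[ R/(z_i,\ z_l-p_l:l\ne i,j).\]
Exchanging $i$ and $j$ changes it only by a shift. Our main result is the following.

\begin{thm}\label{thm:main}
Let $n\ge2$, and let $k$ be algebraically closed of any characteristic. Consider the $\Z_2$-graded Fukaya category of $\cP^n$ whose objects are all closed exact embedded Lagrangian branes with rank one local systems, and all essential immersions with at most $2^{n+1}-1$ double points. It admits a cohomologically full and faithful $A_\infty$ functor to the split closure of $MF(R,W)$. Up to shift, this functor sends
\begin{enumerate}
\item every one of these immersions to $\cO_0$;
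\item every embedded brane to $\cE_p$, for some smooth point $p$ of the critical locus.
\end{enumerate}
Every smooth point occurs. Each embedded brane is quasi-isomorphic, up to shift, to one of the tori $T_I$ with a rank one local system.
\end{thm}

Sheridan's theorem, for $n\ge2$, is the restriction of this statement to the single object $L^n$. Our proof does not use his computation of holomorphic curves. For $L^n$, the only geometric input is the number of double points and the fact that they are essential.

Theorem \ref{thm:emb} comes from an extension of mirror symmetry to subdomains. For a non-empty subset $I$, write $\cO_I=R/(z_l:l\in I)$. We use the $\Z$-grading of \cite{LP}, under which $\cW(\cP^n)$ is identified with matrix factorizations graded by $|z_{n+2}|=2$ and $|z_l|=0$ for $l\le n+1$.

\begin{thm}\label{thm:sub}
Let $X^{in}$ be a Liouville subdomain of the completion of $\cP^n$, and suppose that $X^{in}$ is Weinstein. Over any field, Viterbo restriction identifies $\cW(X^{in})$ with the split closure of the quotient of $\cW(\cP^n)$ by some collection of the objects $\cO_I$.
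\end{thm}

Thus $X^{in}$ is mirror to $W$ on the complement of a union of coordinate subspaces, and only finitely many categories arise. We do not assume that the complementary cobordism is Weinstein, so this answers \cite[Question 1.7]{Sy} for $\cP^n$. The closest earlier result is the classification by Lazarev and Sylvan \cite{LS} for cotangent bundles of simply connected spin manifolds.

\begin{rmk}
Our results concern homotopy types and Floer-theoretic equivalence. We do not prove that the Lagrangians in Theorem \ref{thm:emb} are Hamiltonian isotopic to the $T_I$, or that their smooth structures are standard. We also do not determine which collections occur in Theorem \ref{thm:sub}.
\end{rmk}

\subsection{Motivation: the one-dimensional pair of pants}

When $n=1$, Theorem \ref{thm:emb} says that an exact simple closed curve is parallel to one of the three ends. The curve $L^1$ has three double points. They contribute six Floer generators, with homology classes $\pm e_1,\pm e_2,\pm e_3$, and these are the vertices of a hexagon.

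The hexagon is forced by the mirror. Setting all variables but $z_l$ to zero turns a matrix factorization into a complex over $k[z_l]$. For a compact Lagrangian this complex is torsion, and that produces edges parallel to $e_l$ in the convex hull of the homology classes. In dimension $n$, the same reasoning produces at least $2^{n+2}-2$ vertices.

Rigidity does need $n\ge2$, because $L^1$ carries a one-parameter family of local systems. Algebraically, this family comes from the extension class $\epsilon$ in Lemma \ref{lem:two}.

\subsection{Outline of the paper}

In Section \ref{sec:mf} we classify certain localizations of the category of multigraded matrix factorizations. In Section \ref{sec:mirror} we attach a matrix factorization to each Lagrangian, keeping track of gradings. Section \ref{sec:imm} proves Theorem \ref{thm:imm}, and Section \ref{sec:emb} proves Theorems \ref{thm:sub} and \ref{thm:emb}. These two sections can be read independently of each other. Section \ref{sec:fuk} combines them to prove Theorem \ref{thm:main}.

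\section{Matrix factorizations}\label{sec:mf}

This section is purely algebraic. It adapts known methods to a grading so fine that only finitely many prime ideals are homogeneous.

\subsection{Gradings}

Put $N=n+2$ and $[N]=\{1,\ldots,N\}$. Let $\Gamma=\Z\oplus M$ and $\one=(1,0)$. The {\bf weight} of a degree in $\Gamma$ is its image in $M$. We give $z_l$ the degree
\[ \zeta_l=(0,e_l)\quad(l<N),\qquad \zeta_N=(2,e_N).\]
Then $\sum\zeta_l=2\cdot\one$. For every $j$, the elements $\one$ and $\zeta_l$ ($l\neq j$) form a basis of $\Gamma$. Signs are governed by the parity for which $\one$ is odd and the $\zeta_l$ are even.

We also use gradings by quotients $\Gamma'$ of $\Gamma$. The parity is required to descend to $\Gamma'$, unless $k$ has characteristic $2$. Passing to a quotient is called {\bf coarsening}. A {\bf shift} means a shift by any element of the grading group, and $\Hom^*$ is the sum over all degrees.

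For $K\subset[N]$, put $e_K=\sum_{l\in K}e_l$ and $\tau_K=\sum_{l\in K}(\zeta_l-\one)$, and let $\bar K$ be the complement of $K$. We write $Y\theta_K$ for $Y$ with its degrees raised by $\tau_K$. Note that $\tau_{[N]}=-n\one$.

A {\bf factorization} is a graded $R$-module with an endomorphism of degree $\one$ whose square is $W$. Let $\cT$ be the homotopy category of free factorizations of arbitrary rank, with its usual dg enhancement. Since $R$ is regular, $\cT$ is equivalent to the absolute derived category of all factorizations, and it is compactly generated by the free ones of finite rank \cite[Sections 3.6, 3.11]{Po}. In particular, every factorization defines an object of $\cT$, and short exact sequences give exact triangles. Let $\cD\subset\cT$ be the subcategory of compact objects.

The module $\cO_I$, with zero differential, is resolved by a Koszul factorization of rank $2^{|I|}$ (see \cite{Dy}). If $|I|\ge2$, the entries of the Koszul differential lie in the ideal $(z_l:l\in I)$. We have $\cO_0=\cO_{[N]}=k$.

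Write $Y/z_l$ for the cone of multiplication by $z_l$, and $Y/z_I$ for the iterated cone. If $Y$ is free and $I\ne\emptyset$, then
\[ Y_I:=Y\otimes_R\cO_I\]
is an honest complex, and it represents $Y/z_I$ in $\cT$. By self-duality of the Koszul factorization,
\begin{equation}\label{eq:dual}
H(Y_I)\cong\Hom^*(\cO_I,Y),\quad\text{up to a shift depending only on $I$.}
\end{equation}

\subsection{Localizations}

For the rest of this section the grading group is $\Gamma$. An {\bf ideal} of $\cT$ is a triangulated subcategory closed under direct sums and all shifts. Ideals are closed under retracts. Define
\[ \kappa_I=\cO_I[z_l^{-1}:l\notin I],\qquad Y\langle I\rangle=(Y/z_I)[z_l^{-1}:l\notin I].\]
The ring $\kappa_I$ is a graded field. If $|I|\ge2$, the complex computing $\Hom^*(\cO_I,\kappa_I)$ has zero differential, so $\kappa_I$ is a non-zero object of $\cT$.

\begin{lem}\label{lem:fibre}
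An object $Y$ generates the same ideal as the objects $Y\langle I\rangle$, $I\subset[N]$. The object $Y\langle I\rangle$ vanishes if $|I|\le1$. Otherwise it is a direct sum of shifts of $\kappa_I$.
\end{lem}
\begin{proof}
Ideals are closed under cones and telescopes of multiplication maps. Conversely, the fibre of $Y\to Y[z_l^{-1}]$ is a homotopy colimit of iterated extensions of shifts of $Y/z_l$. So $Y$ lies in the ideal generated by $Y/z_l$ and $Y[z_l^{-1}]$. Applying this to each variable proves the first claim.

If $I\subset\{i\}$, then $\partial W/\partial z_i$ acts invertibly on $Y\langle I\rangle$. It also acts by zero on every object, as one sees by differentiating the equation $d^2=W$. If $|I|\ge2$, then $Y\langle I\rangle$ is a complex over the graded field $\kappa_I$, and therefore splits.
\end{proof}

The next result is a multigraded case of the classification of localizing subcategories, and of the telescope conjecture, for hypersurface singularities. We follow the method of \cite{BIK,St}.

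\begin{prop}\label{prop:loc}
Let $Q:\cT\to\cL$ be an exact functor commuting with shifts. Suppose its right adjoint is fully faithful and preserves direct sums, and use the adjoint to regard $\cL$ as a subcategory of $\cT$. Set
\[ \Delta=\{I\subset[N]:|I|\ge2,\ \kappa_I\in\cL\}.\]
Then:
\begin{enumerate}
\item $\cL$ is the ideal generated by the $\kappa_I$ with $I\in\Delta$;
\item if $J\in\Delta$, $I\subset J$ and $|I|\ge2$, then $I\in\Delta$;
\item $\cK:=\ker Q$ is the ideal generated by the $\cO_I$ with $|I|\ge2$ and $I\notin\Delta$.
\end{enumerate}
\end{prop}
\begin{proof}
Both $\cK$ and $\cL$ are ideals, and $\Hom^*(\cK,\cL)=0$. By Lemma \ref{lem:fibre}, each is generated by the $\kappa_I$ that it contains. This proves (1).

For $|J|\ge2$, take a triangle $Y'\to\kappa_J\to Y''$ with $Y'\in\cK$ and $Y''\in\cL$. Since $\kappa_J\langle J\rangle\neq0$, one of $Y'\langle J\rangle$ and $Y''\langle J\rangle$ is non-zero. Hence $\kappa_J$ lies in exactly one of $\cK$ and $\cL$.

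If (2) fails, there are $I$ and $J=I\sqcup\{l\}$ with $|I|\ge2$, $\kappa_I\in\cK$ and $\kappa_J\in\cL$. Let $Y=\cO_I[z_m^{-1}:m\notin J]$, a submodule of $\kappa_I$. The quotient $\kappa_I/Y$ is an increasing union of iterated extensions of shifts of $\kappa_J$, so it lies in $\cL$. The map $\kappa_I\to\kappa_I/Y$ therefore vanishes in $\cT$, and $\kappa_I$ is a retract of $Y$. But $\Hom^*(\cO_I,Y)$ is a free $Y$-module, so it has no non-zero submodule on which $z_l$ acts invertibly. This contradicts $\Hom^*(\cO_I,\kappa_I)\neq0$.

For (3), the object $\cO_I\langle J\rangle$ vanishes unless $J\supset I$. By (2) and Lemma \ref{lem:fibre}, $\cO_I\in\cK$ whenever $|I|\ge2$ and $I\notin\Delta$. Conversely, $\kappa_I$ lies in the ideal generated by $\cO_I$.
\end{proof}

\subsection{Coherent sheaves}

Let $A_j=k[z_l:l\ne j]/(W/z_j)$. The following equivalence is due to Isik and Shipman \cite{Is,Shi}. We give a proof because we need it with weights and in every characteristic.

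\begin{lem}\label{lem:isik}
The functor $\Phi_j(Y)=Y\otimes k[z_j]$ is an equivalence from the bounded derived category of finitely generated $M$-graded $A_j$-modules to $\cD$. Forgetting weights, it is a fully faithful functor from $D^b(A_j)$ to factorizations graded by $|z_j|=2$ and $|z_l|=0$ for $l\ne j$.
\end{lem}
\begin{proof}
We measure cohomological degree using the basis $\one,\zeta_l$ ($l\neq j$). The object $\Phi_j(A_j)$ is resolved by the factorization $(W/z_j,z_j)$. Thus $\hom(\Phi_jA_j,\Phi_jY)$ is the two-term complex given by multiplication by $z_j$ on $Y\otimes k[z_j]$, which is quasi-isomorphic to $Y$. It follows that $\Phi_j$ is bijective on morphisms out of perfect complexes.

For any $Y$ and $r\gg0$, there is a triangle $Y'\to Y\to Y''[r]$ with $Y'$ perfect and $Y''$ a module. A free resolution of $Y''$ over $k[z_l:l\neq j]$, together with its higher homotopies \cite[Section 7]{Ei}, resolves $\Phi_jY''$ by a free factorization generated in degrees $\le0$. For a fixed target $Y_2$, both $Y_2$ and $\Phi_jY_2$ are bounded below. So in any given degree, morphisms $Y''[r]\to Y_2$ and $\Phi_jY''[r]\to\Phi_jY_2$ vanish for large $r$. This proves full faithfulness, with or without weights.

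The image contains $\cO_I$ if $j\notin I$. If $j\in I$ and $|I|\ge2$, it contains $\cO_I=\cO_{I\setminus\{j\}}/z_j$. The shifts of these objects generate $\cT$ by Lemma \ref{lem:fibre}, so they split-generate $\cD$.
\end{proof}

\section{The mirror of a Lagrangian}\label{sec:mirror}

In this section we recall the results on wrapped Fukaya categories that we need, and refine them to take weights into account.

\subsection{The wrapped Fukaya category}

Let $X$ be the Liouville completion of $\cP^n$. Wrapped categories are taken to be triangulated and split-closed.

\begin{thm}[\cite{CDGG,GPS}]\label{thm:gen}
The wrapped Fukaya category of a Weinstein manifold is generated by its Lagrangian cocore discs. This holds for any choice of grading, including the ungraded theory in characteristic $2$.
\end{thm}

\begin{thm}[{\cite[Corollary 1.1.2]{LP}}]\label{thm:LP}
There is a grading $\eta$ on $X$ such that $\cW(X)\simeq D^b(A_N)$ over any field.
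\end{thm}

We also use the description of this equivalence in \cite{LP}, where $\cP^n$ is viewed as a symmetric product of a punctured sphere. The free module $A_N$ corresponds to a Lagrangian disc $P$, which is a product of arcs. The element $z_l\in HW^0(P,P)$ corresponds to going once around the $l$th puncture, so its homology class is $e_l$.

The grading $\eta$ identifies $\Gamma$ with the first homology of the bundle of Lagrangian Grassmannians of $X$. Floer complexes between discs are $\Gamma$-graded, by index and homology class. A Lagrangian immersion has a Gauss map
\[ d_L:H_1(L;\Z)\to\Gamma,\]
whose two components are the Maslov class and the map to $M$. It admits a $\Gamma'$-grading precisely when $d_L$ vanishes in $\Gamma'$; see \cite[Section 3]{Sh15}. Closed branes will be spin, unless $k$ has characteristic $2$.

An essential immersion lifts to an embedding in the cover $X_d\to X$ with group $M/dM$, for all large $d$. As in \cite[Section 3.1]{Sh11}, we define its Floer theory by lifting holomorphic curves to such a cover.

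\subsection{Mirror objects with weights}

\begin{lem}\label{lem:coarse}
A graded module $Y$ over a graded $A_\infty$ category is perfect if and only if a given coarsening of it is perfect. In that case, $\hom(Y,-)$ commutes with coarsening.
\end{lem}
\begin{proof}
Coarsening $u$ has a right adjoint $r$ which preserves sums, and $ruY'$ is the sum of the shifts of $Y'$ by the kernel of the map of grading groups. If $uY$ is compact, then $\Hom(Y,ru(-))=\Hom(uY,u(-))$ preserves sums. So does its retract $\Hom(Y,-)$. The remaining claims are clear for representable modules, and hence for perfect ones.
\end{proof}

Let $\cG$ be the $\Gamma$-graded $A_\infty$ category whose objects are $P$ and the cocores of $X$.

\begin{prop}\label{prop:mirror}
The derived category of $\Gamma$-graded $\cG$-modules is equivalent to $\cT$. Each closed exact $\Gamma'$-graded brane $L$, embedded or essential, determines a compact $\Gamma'$-graded factorization $E_L$. The assignment $L\mapsto E_L$ is a cohomologically full and faithful $A_\infty$ functor, compatible with shifts and coarsening.
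\end{prop}
\begin{proof}
The cohomology of $CW^*(P,P)$ is $A_N$, in cohomological degree zero. So $CW^*(P,P)$ is quasi-isomorphic to $A_N$ by maps preserving weights, and $\hom(P,-)$ sends $\cG$ to bounded complexes of graded $A_N$-modules. After forgetting weights this is the functor of Theorem \ref{thm:LP}, so it is fully faithful.

For any bounded complex $Y$ of finitely generated graded modules, $\hom(\cG,Y)$ is perfect, and the evaluation map $\hom(\cG,Y)\otimes_\cG\cG\to Y$ is a quasi-isomorphism. Indeed, both statements hold after forgetting weights, and Lemma \ref{lem:coarse} applies. By Lemma \ref{lem:isik}, perfect $\cG$-modules are therefore equivalent to $\cD$, and all $\cG$-modules are equivalent to $\cT$. Morphism complexes between compact objects commute with coarsening. So perfect $\Gamma'$-graded $\cG$-modules embed fully and faithfully in compact $\Gamma'$-graded factorizations.

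It remains to show that the Yoneda module $CW^*(\cG,L)$ is perfect, and that the Yoneda functor is fully faithful. For embedded $L$, this is Theorem \ref{thm:gen} after forgetting weights. For essential $L$, apply that theorem to an embedded lift in $X_d$, whose cocores are the lifts of those of $X$. It shows that $L$ is generated by shifts of $\cG$ once weights are reduced modulo $d$. In both cases, Lemma \ref{lem:coarse} restores the finer grading.
\end{proof}

\begin{rmk}\label{rmk:twist}
Twisting by a local system $t\in\Hom(M,k^*)$ on $X$ preserves each disc, and rescales the morphisms of $\cG$ according to their weights. Proposition \ref{prop:mirror} therefore extends to branes twisted by such local systems. On the mirror, twisting is the action $z_l\mapsto t(e_l)^{\pm1}z_l$, with the sign fixed by conventions.
\end{rmk}

\section{Immersed Lagrangians}\label{sec:imm}

The aim of this section is to prove Theorem \ref{thm:imm}, and to identify the mirror of an extremal immersion. The grading group is either $\Gamma$, or $M$ with $k$ of characteristic $2$. In the second case $\one=0$, and a `complex' is a module with a square-zero endomorphism of weight zero.

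Our use of extreme weights is in the spirit of grade restriction windows \cite{HL}, and of lower bounds for multigraded Betti numbers \cite{BD}.

\subsection{Newton polytopes}

Let $U$ be a non-zero graded vector space with finitely many weights, and let $\phi\in\Hom(M,\R)$. We write $U^\phi$ for the sum of those non-zero weight spaces of $U$ on which $\phi$ is largest.

The hyperplanes $\phi(e_l)=0$ divide $\Hom(M,\R)$ into $2^N-2$ open {\bf chambers}. They are indexed by the proper non-empty subsets $K=\{l:\phi(e_l)>0\}$. The {\bf wall} $(K,l)$ separates the chambers $K$ and $K\sqcup\{l\}$. It consists of those $\phi$ which vanish on $e_l$, are positive on $e_m$ for $m\in K$, and are negative on the remaining $e_m$.

\begin{lem}\label{lem:initial}
Let $C$ be a complex of $R$-modules whose cohomology is non-zero and has finitely many weights. Then
\[ H(C/z_l)^\phi\cong\begin{cases}H(C)^\phi&\text{if }\phi(e_l)<0,\\ H(C)^\phi\,\theta_{\{l\}}&\text{if }\phi(e_l)>0.\end{cases}\]
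\end{lem}
\begin{proof}
Use the exact sequence
\begin{equation}\label{eq:les}
0\to\operatorname{coker}(z_l)\to H(C/z_l)\to\ker(z_l)\,\theta_{\{l\}}\to0,
\end{equation}
where $z_l$ acts on $H(C)$. If $\phi(e_l)<0$, then $H(C)^\phi$ injects into the cokernel, and $\phi$ is strictly smaller on the right-hand term. If $\phi(e_l)>0$, then $H(C)^\phi$ lies in the kernel, and after the shift $\phi$ is strictly larger there than on the left-hand term.
\end{proof}

Now fix a non-zero compact object $E$ for which $H:=\Hom^*(E,E)$ is finite-dimensional. Let $\Pi\subset M\otimes\R$ be the convex hull of the weights of $H$.

\begin{prop}\label{prop:poly}
The polytope $\Pi$ has at least $2^N-2$ vertices, and contains $0$ in its interior.
\end{prop}
\begin{proof}
Put $C=\hom(E,E)$ and $V=H(E_{[N]})$. The space $V$ is finite-dimensional, and $C/z_{[N]}\simeq\End_k(V)$. For $\phi$ in the chamber $K$, Lemma \ref{lem:initial} gives
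\begin{equation}\label{eq:chamber}
H^\phi\,\theta_K\cong\Hom_k(V^{-\phi},V^\phi).
\end{equation}

Next let $\phi$ lie on the wall $(K,l)$, and consider the complex $\bar E=E\otimes_Rk[z_l]$. The element $z_l$ acts nilpotently on $E$, since $H$ is finite-dimensional and $e_l\ne0$. As $k[z_l]$ is a principal ideal domain, $\bar E$ is homotopy equivalent to a finite sum of shifts of the complexes
\[ Z_c=\big\{k[z_l]\xrightarrow{\ z_l^c\ }k[z_l]\big\},\qquad c\ge1.\]
The function $\phi$ is constant on the weights of each summand. Let $\bar E^\phi$ be the sum of the summands on which it is largest.

The cohomology of $\hom(Z_c,Z_{c'})$ is the kernel plus the shifted cokernel of $z_l^c$ acting on $k[z_l]/z_l^{c'}$. It has dimension $2\min(c,c')$. The weights of the first part are non-negative multiples of $e_l$, and those of the second are negative multiples. Applying Lemma \ref{lem:initial} to all variables other than $z_l$, we obtain
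\begin{equation}\label{eq:wall}
H^\phi\,\theta_K\cong H\big(\hom_{k[z_l]}(\bar E^{-\phi},\bar E^\phi)\big).
\end{equation}
In particular, $H^\phi$ has two distinct weights differing by a multiple of $e_l$.

The interior of the normal cone at a vertex of $\Pi$ therefore misses every wall. It is open, and the walls are dense in the hyperplanes, so it misses the hyperplanes as well. Being convex, it lies in a single chamber. These cones are dense in $\Hom(M,\R)$, so every chamber contains at least one of them. This proves the bound.

By \eqref{eq:chamber}, the maximum of $\phi$ on $\Pi$ equals the $\phi$-width of the weights of $V$, minus $\frac12\sum_l|\phi(e_l)|$. This is an even function of $\phi$, so $\Pi=-\Pi$. Finally, $\Pi$ has full dimension, because it contains segments parallel to every $e_l$.
\end{proof}

\subsection{The extremal case}

Put $S=\cO_{\{1\}}=k[z_2,\ldots,z_N]$. The graded space $\Ext_S(k,k)$ has one basis element in each degree $-\tau_J$, for $J\subset\{2,\ldots,N\}$. So there is no non-zero class $k\to k\theta_{\{1\}}$ of weight zero. Up to scale there is exactly one class $k\theta_{\{1\}}\to k$ of weight zero, and its degree is $-\tau_{[N]}=n\one$.

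\begin{lem}\label{lem:two}
Let $Y$ be a free factorization, possibly of infinite rank, such that $H(Y_{\{1\}})$ has finitely many weights. Let $U\ne0$ be a vector space in degree zero. Suppose that $H(Y_{[N]})^\phi\cong U\theta_K$ for every chamber $K$ and every $\phi$ in it. Then there is an exact triangle of complexes of $S$-modules
\[ U\to Y_{\{1\}}\to U\theta_{\{1\}}\xrightarrow{\ \epsilon\ }U[1].\]
If the grading group is $\Gamma$ and $n\ge2$, then $\epsilon=0$.
\end{lem}
\begin{proof}
Apply Lemma \ref{lem:initial} to $z_2,\ldots,z_N$. It shows that $H(Y_{\{1\}})^\phi$ is $U$ if $\phi(e_1)<0$, and is $U\theta_{\{1\}}$ if $\phi(e_1)>0$. The weights of $H(Y_{\{1\}})$ therefore lie in the segment $[0,e_1]$, whose only lattice points are its ends.

Express weights in the basis $e_2,\ldots,e_N$. The weights with non-negative coordinate sum span a subcomplex of $S$-modules in $Y_{\{1\}}$. This subcomplex has cohomology $U$, and the quotient has cohomology $U\theta_{\{1\}}$. A complex whose cohomology has a single weight is quasi-isomorphic to that cohomology, again by truncation. This gives the triangle. The class $\epsilon$ has degree $\one$, and in $\Gamma$ this differs from $n\one$ when $n\ge2$.
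\end{proof}

\begin{prop}\label{prop:extreme}
Suppose that $n\ge2$, and that the weight spaces $H_m$ with $m\neq0$ have total dimension $2^N-2$.
\begin{enumerate}
\item If the grading group is $M$ and the algebra $H_0$ is local, then $\dim H_0\le2$.
\item If the grading group is $\Gamma$, then $E$ is isomorphic to a shift of $\cO_0$.
\end{enumerate}
\end{prop}
\begin{proof}
By Proposition \ref{prop:poly} and its proof, the non-zero weights are exactly the vertices of $\Pi$. Each has multiplicity one, and their normal cones are the closures of the chambers. Thus $H^\phi$ has dimension one for $\phi$ in a chamber, and dimension two for $\phi$ on a wall.

By \eqref{eq:chamber}, $V^\phi$ is a line for all $\phi$ in the chamber $K$. It is locally constant in $\phi$, so it is spanned by a vector $v_K$ independent of $\phi$. By \eqref{eq:wall}, for $\phi$ on the wall $(K,l)$, the complex $\bar E^\phi$ is a single shifted copy of some $Z_c$. Then $V^\phi$ is spanned by $v_K$ and $v_{K\cup\{l\}}$. Writing $c=c(K,l)$, we have
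\[ \deg v_{K\cup\{l\}}-\deg v_K=c(K,l)\,\zeta_l-\one.\]
Equation \eqref{eq:wall} also shows that, for any two opposite walls, one of the two exponents equals $1$.

Suppose $(K,l)$ and $(K\sqcup\{m\},l)$ are both walls. Compare weights along the two routes from $K$ to $K\cup\{l,m\}$. Since $e_l$ and $e_m$ are linearly independent, we get $c(K,l)=c(K\cup\{m\},l)$. The set $[N]\setminus\{l\}$ has $n+1\ge3$ elements, so its proper non-empty subsets are connected under adding or removing an element. Hence $c(K,l)$ depends only on $l$, and it must equal $1$.

After shifting $E$, we may therefore assume that $\deg v_K=\tau_K$ for all $K$. By \eqref{eq:chamber}, the vertex of $\Pi$ for the chamber $K$ is $e_K$, and
\begin{equation}\label{eq:deg}
H_{e_K}\text{ is a line in degree }-\tau_{\bar K}.
\end{equation}
The cohomology of $E_{\{1\}}$ is finitely generated and killed by powers of the variables. So Lemma \ref{lem:two} applies to $E$, with $U=k$.

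(1) Let $H'$ be the weight zero part of $H(C/z_1)=\Ext_S(E_{\{1\}},E_{\{1\}})$. We compute it from the triangle of Lemma \ref{lem:two}. If $\epsilon\ne0$, it has dimension one. If $\epsilon=0$, it has dimension three and contains a non-trivial idempotent.

Let $r\in\{0,1\}$ be the rank of $z_1:H_{-e_1}\to H_0$. By \eqref{eq:les},
\[ \dim H'=\dim H_0+1-2r.\]
If $r=0$, this gives $\dim H_0\le2$. If $r=1$, then \eqref{eq:les} shows that the algebra homomorphism $H_0\to H'$ is onto. Then $H'$ is local, so $\epsilon\ne0$ and $\dim H_0=2$.

(2) Here $\epsilon=0$, so $E/z_1\cong\cO_0\oplus\cO_0\theta_{\{1\}}$ in $\cD$. By \eqref{eq:deg}, the space $H_{e_1}$ lies in degree $\zeta_1+(n-1)\one\ne\zeta_1$. So $z_1$ acts on $E$ by zero, and
\[ E\oplus E\theta_{\{1\}}\cong\cO_0\oplus\cO_0\theta_{\{1\}}.\]
The category $\cD$ is split-closed and has finite-dimensional morphism spaces in each degree, so it is Krull--Schmidt. The degree zero endomorphisms of $\cO_0$ are scalars, so $\cO_0$ is indecomposable. The result follows.
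\end{proof}

\subsection{Proof of Theorem \ref{thm:imm}}\label{subsec:proofimm}

Let $L$ be essential, with $\delta$ double points. Take $k$ of characteristic $2$, and grade by $M$. This is possible whatever the Maslov class of $L$ may be. By Proposition \ref{prop:mirror},
\[ H=\Hom^*(E_L,E_L)\cong HF^*(L,L).\]
Each double point contributes two generators of non-zero weight to the Floer complex. The weight zero part is the Floer complex of an embedded exact lift. So $H_0\cong H^*(L;k)$, which is a non-zero local algebra. Proposition \ref{prop:poly} gives $2\delta\ge2^N-2$, which is the required bound.

Suppose that equality holds and $n\ge2$. By Proposition \ref{prop:extreme}(1), $L$ is a mod $2$ homology sphere. It is therefore orientable and spin, and $H^1(L;\Z)=0$. So $L$ is a $\Gamma$-graded brane over every field. Proposition \ref{prop:extreme}(2) now gives
\begin{equation}\label{eq:origin}
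E_L\cong\cO_0\quad\text{up to shift, over every field.}
\end{equation}
The weight zero part of $\Hom^*(\cO_0,\cO_0)$ is two-dimensional, so $L$ is an integral homology sphere.

To handle $\pi=\pi_1(L)$, we borrow from \cite{Ab12} the idea of using local systems of infinite rank. Work in characteristic $2$, and let $\xi$ be the local system with fibre $U=k[\pi]$. The pair $(L,\xi)$ defines a module over the category containing $\cG$ and $L$, and hence an object $Y\in\cT$. Since $\cG$ generates $L$,
\[ \Hom^*(E_L,Y)\cong HF^*(L,(L,\xi)).\]
Each complex $CW^*(G,(L,\xi))$, for $G\in\cG$, occupies finitely many degrees. By \eqref{eq:dual}, so does $H(Y_{\{1\}})$.

By \eqref{eq:dual} and \eqref{eq:origin}, $H(Y_{[N]})$ is a shift of $HF^*(L,(L,\xi))$. The latter has $H^*(L;\xi)$ in weight zero. In each of the other $2^N-2$ weights it has one copy of $U$, in the same degree as for the trivial local system. So Lemma \ref{lem:two} applies after a shift, and gives $Y_{\{1\}}\simeq U\oplus U\theta_{\{1\}}$. Hence
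\[ H(Y_{[N]})\cong\bigoplus_{K\subset[N]}U\theta_K.\]
Taking weight zero, we find $H^0(L;\xi)\cong U$ as vector spaces. But $H^0(L;\xi)=k[\pi]^\pi$ has dimension at most one. So $\pi$ is trivial, and $L$ is a homotopy sphere. \qed

\section{Embedded Lagrangians}\label{sec:emb}

In Section \ref{subsec:sub} we prove Theorem \ref{thm:sub}. In Section \ref{subsec:cot} we apply it to a Weinstein neighbourhood of a closed Lagrangian.

\subsection{Weinstein subdomains}\label{subsec:sub}

We give subdomains the grading restricted from $X$. The symplectic input is the following theorem of Sylvan.

\begin{thm}[{\cite[Theorem 1.8]{Sy}}]\label{thm:Sy}
Let $X^{in}\subset X$ be a Liouville subdomain, with $X$ and $X^{in}$ each Weinstein. Then Viterbo restriction $\cW(X)\to\cW(X^{in})$ is a homological epimorphism. That is, the induced functor on module categories has a fully faithful right adjoint.
\end{thm}

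\begin{proof}[Proof of Theorem \ref{thm:sub}]
Let $\cG^{in}$ be the category of cocores of $X^{in}$, graded by $\Gamma$ using the inclusion into $X$. The Viterbo functor of \cite{GPS,Sy} is given by a bimodule of wrapped Floer complexes between stabilizations of the discs in $\cG$ and $\cG^{in}$. These complexes are computed in an auxiliary Liouville sector which is homotopy equivalent to $X$. The bimodule is therefore $\Gamma$-graded. Tensoring with it defines a functor
\[ Q:\cT\to\cL,\]
where $\cL$ is the derived category of $\Gamma$-graded $\cG^{in}$-modules.

By Lemma \ref{lem:coarse}, $Q$ sends the objects of $\cG$ to perfect modules. Consequently its right adjoint $Q^R$ preserves sums and commutes with forgetting weights. The counit of the adjunction is an isomorphism after forgetting weights, by Theorem \ref{thm:Sy}, so it is an isomorphism. Proposition \ref{prop:loc} now shows that $\ker Q$ is generated by the shifts of some of the $\cO_I$.

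The kernel of the Viterbo functor on modules without weights is generated by the fibres of the unit maps $G\to Q^RQG$, for $G\in\cG$. These fibres are coarsenings of objects of $\ker Q$. So this kernel is generated by the same objects $\cO_I$. They are compact, and the theorem follows by passing to compact objects \cite{Ne}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:emb}}\label{subsec:cot}

As $L$ is exact, we can change the Liouville form by an exact form so that a small disc bundle $X^{in}=D^*L$ is a Liouville subdomain. Let $Q$ and $\cL\subset\cT$ be as above, and let $\Delta$ be as in Proposition \ref{prop:loc}. The cotangent fibre is a compact object $F$ of $\cL$, and its shifts generate $\cL$. Put $\pi=\pi_1(L)$.

Assume for now that $k$ has characteristic $2$, or that $L$ is spin. The wrapped Floer algebra of a cotangent fibre is the homology of the based loop space \cite{AbS,Ab12b}, so
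\[ B:=\Hom^*(F,F)\cong H_{-*}(\Omega L;k).\]
With a suitable orientation convention for loops, the homology group $H_q$ of the component $\gamma\in\pi$ lies in degree $d_L(\gamma)-q\one$.

Since $B\ne0$, the set $\Delta$ is non-empty. By Proposition \ref{prop:loc}(2), it contains a pair $I=\{i,j\}$. Let $\Gamma_I\subset\Gamma$ be spanned by the $\zeta_l$ with $l\notin I$. The quotient $\Gamma/\Gamma_I$ is free, with basis $\one,\zeta_i$.

\smallskip
\noindent\emph{Step 1: $d_L$ takes values in $\Gamma_I$.}
The space $\Hom^*(F,\kappa_I)$ is non-zero, because $F$ generates. It is finite-dimensional over the graded field $\kappa_I$, because $F$ is split-generated by $Q(\cD)$. Its degrees therefore form a finite non-empty subset of $\Gamma/\Gamma_I$. Each $\gamma\in\pi$ gives a unit of $B$, so translation by $d_L(\gamma)$ preserves this subset. As $\Gamma/\Gamma_I$ is torsion-free, $d_L(\gamma)\in\Gamma_I$.

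\smallskip
\noindent\emph{Step 2: $\Delta=\{I\}$.}
By Step 1, $B$ is supported in the degrees $\Gamma_I-q\one$ with $q\ge0$. Neither $\zeta_i$ nor $\zeta_j$ has this form, so $z_i$ and $z_j$ act on $F$ by zero. For $J\in\Delta$, the space $\Hom^*(F,\kappa_J)$ is non-zero, and the variables outside $J$ act invertibly on it. Hence every $J\in\Delta$ contains $I$. If some $J$ were larger than $I$, it would contain another pair, and that pair would belong to $\Delta$. This is impossible.

\smallskip
\noindent\emph{Step 3: computation of $B$.}
Let $\sigma=\cO_{\{i\}}[z_l^{-1}:l\notin I]$. Then $\kappa_I=\sigma/z_j$, so $F$ lies in the ideal generated by $\sigma$, by Proposition \ref{prop:loc}(1). On this ideal, $\Hom^*(\sigma,-)=\Hom^*(\cO_{\{i\}},-)$ preserves sums. Using the factorization $(z_i,W/z_i)$, we compute
\[ \Hom^*(\sigma,\sigma)=\big(R/(z_i,W/z_i)\big)[z_l^{-1}:l\notin I]=\kappa_I.\]
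This is a graded field, so $F$ is a direct sum of shifts of $\sigma$. By the finiteness in Step 1, the number $r$ of summands is finite.

The difference between any two of the shifts occurs as a degree of $B$, with both signs. By Step 2, it must lie in $\Gamma_I$. So $B$ is the algebra of $r\times r$ matrices over $\kappa_I$, and is supported in $\Gamma_I$. It follows that
\[ H_q(\Omega L;k)=0\quad(q>0),\qquad k[\pi]\cong\operatorname{Mat}_r(\kappa_I).\]
The augmentation $k[\pi]\to k$ forces $r=1$. Since $\kappa_I$ is one-dimensional in each degree of $\Gamma_I$,
\begin{equation}\label{eq:pi}
d_L:\pi\to\Gamma_I\quad\text{is an isomorphism.}
\end{equation}
Moreover, $\Gamma_I$ projects isomorphically onto $M_I$. The vanishing of the higher loop homology implies that the universal cover of $L$ is $k$-acyclic.

\smallskip
\noindent\emph{Step 4: conclusion.}
Apply Steps 1--3 in characteristic $2$, where nothing was assumed about $L$. We obtain $\pi\cong M_I\cong\Z^n$, and the classifying map $L\to T^n$ is an isomorphism on mod $2$ cohomology. By the Wu formula, $L$ is orientable and spin. Steps 1--3 then apply over every field. So the universal cover of $L$ is acyclic over $\Z$, and hence contractible. The subgroups $M_I$ are distinct, so $I$ is unique. \qed

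\subsection{The standard tori}\label{subsec:tori}

We recall why every pair $I$ occurs. In suitable affine coordinates $u_l$ ($l\notin I$), the pair of pants is the subset of $(\C^*)^n$ where $g=1+\sum u_l$ is non-zero. Let $\chi\ge0$ be a smooth convex function which vanishes exactly on $[-1,\infty)$. Then
\[ h=\sum_l(\log|u_l|+c)^2+\chi(\log|g|)\]
is exhausting and strictly plurisubharmonic. For large $c$, its minimum locus is the torus $\{|u_l|=e^{-c}\}$. The Liouville form $-d^ch$ vanishes there, so this torus is exact Lagrangian. Up to exact symplectomorphism isotopic to the identity, the completion is independent of the plurisubharmonic function \cite[Theorem 1.4]{CE}. We thus obtain an exact torus $T_I\subset X$ with first homology $M_I$.

\begin{rmk}\label{rmk:parity}
By \eqref{eq:pi}, every $\zeta_l$ is the Gauss lift of a loop in an orientable Lagrangian. So our parity on $\Gamma$ is the orientation character. In other words, coarsening to $\Z_2$ gives the usual grading of oriented branes.
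\end{rmk}

\section{Computation of the Fukaya category}\label{sec:fuk}

We now put the pieces together.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:emb}, the first homology of an embedded brane is a direct summand of $M$. So every rank one local system on it extends to $X$. Proposition \ref{prop:mirror} with $\Gamma'=\Z_2$, together with Remarks \ref{rmk:twist} and \ref{rmk:parity}, provides the full and faithful functor. Statement (1) follows from Theorem \ref{thm:imm} and \eqref{eq:origin}.

For (2), let $L$ be an embedded brane whose first homology is $M_I$, with $I=\{i,j\}$. We first give it the trivial local system. By \eqref{eq:pi}, $L$ can be graded by $\Gamma/\Gamma_I$. In particular, it can be graded by the quotient $\Z$ in which $|z_j|=2$ and $|z_l|=0$ for $l\ne j$. By Lemma \ref{lem:isik}, $E_L=\Phi_jY$ for some $Y\in D^b(A_j)$ with
\[ \Ext^*(Y,Y)\cong H^*(T^n;k).\]
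The cohomology $H^*(Y)=\Hom^*(A_j,Y)$ is finite-dimensional, because $L$ is compact and $A_j$ is split-generated by discs. Since $\Ext^0(Y,Y)=k$, the support of $Y$ is a single point $p$.

Suppose that $Y$ had cohomology in two degrees. Any two non-zero modules of finite length supported at $p$ admit a non-zero map between them. A map from the top cohomology to the bottom cohomology would then give a non-zero class in $\Ext^{<0}(Y,Y)$. So $Y$ is a module, up to shift. A non-zero composite $Y\to k(p)\to Y$ is a scalar, and hence $Y\cong k(p)$.

As $\Ext^*(k(p),k(p))$ is bounded, $p$ is a regular point of $\operatorname{Spec}A_j$. So exactly one coordinate $p_l$ with $l\neq j$ vanishes. In the grading by $\Gamma/\Gamma_I$, the algebra $HF^*(L,L)$ is supported in $\Z\one$, which does not contain $\zeta_i$. Thus $z_i$ acts by zero, and the vanishing coordinate is $p_i$. Setting $p_j=0$, we obtain $E_L\cong\cE_p$ up to shift.

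By Remark \ref{rmk:twist}, the group $\Hom(M_I,k^*)$ of local systems on $L$ acts on $p$ by rescaling its $n$ non-zero coordinates. This action is simply transitive on the points whose vanishing coordinates are exactly $p_i$ and $p_j$. This proves (2) for all local systems. The same argument applies to $T_I$, so every smooth point occurs, and it occurs for a unique local system on $T_I$ once a spin structure is fixed. Full faithfulness gives the last assertion.
\end{proof}

\begin{rmk}
Matrix factorizations with disjoint supports are orthogonal. So no object supported at a singular point of the critical locus of $W$, other than zero, is split-generated by closed exact embedded branes. In particular, immersed Lagrangians cannot be avoided if one wants to realize $\cO_0$, and Theorem \ref{thm:imm} shows that Sheridan's sphere has as few double points as any essential immersion.
\end{rmk}

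\end{document}
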